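\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tF}{\tilde F}
\newcommand{\te}{\tilde\eta}
\newcommand{\jb}{\bar\jmath}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Kubo's formula and Joule heating]{Kubo's formula and Joule heating\\ in the weakly disordered Anderson model}
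\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We switch on a constant electric field $F$ in the Anderson model on $\Z^d$, $d\ge3$, with small disorder $\lambda$, and follow the unitary dynamics of a Fermi gas without a heat bath and without expanding in $F$. For times $\lambda^{-2}\ll t\le\lambda^{-2-\kappa_0}$ we prove that the mean current is given by Kubo's formula as long as $t\ll\lambda^2/F^2$. This condition is sharp. On the time scale $\lambda^2/F^2$ the energy distribution solves a diffusion equation, and the current follows an explicit nonlinear law. The main tool is a two-resolvent law whose stability operator is a Dirichlet form in the energy variable.
\end{abstract}

\maketitle

{\footnotesize \textit{Keywords:} Linear response, Anderson model, Energy diffusion, Two-resolvent law.

\textit{2020 Mathematics Subject Classification:} 82C44, 82C70, 81Q10.}

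\section{Introduction}

Kubo's formula \cite{Kubo} computes the conductivity of a metal by first order perturbation theory in the electric field. In an experiment, however, the field is fixed and acts for a very long time, so that microscopic perturbation theory breaks down. This is van Kampen's objection \cite{vK}, and the justification of the formula is Problem 4B on Simon's list \cite{Simon}. In a closed metal there is a second obstacle: the current heats the sample, so the formula cannot hold forever. One has to find the range of times in which it holds, and the law that replaces it afterwards.

The basic model of a disordered metal is the Anderson Hamiltonian $H=H_0+\lambda V$ on $\ell^2(\Z^d)$. The gas starts in an equilibrium state $f(H)$, for example with a Fermi--Dirac function $f$. A field $F>0$ is then applied along the first coordinate $X$:
\begin{equation}\label{eq:state}
\varrho_t:=U_t f(H)U_t^*,\qquad U_t:=\ee^{-\ii tH_F},\qquad H_F:=H-FX .
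\end{equation}
With the velocity $v:=\ii[H,X]$ and the trace per unit volume $\tau$, the \emph{mean current} is
\begin{equation}\label{eq:current}
\jb(t):=\frac1t\int_0^t\tau(v\varrho_s)\dif s .
\end{equation}
Linear response theory replaces $\jb(t)/F$ by its limit as $F\to0$ at fixed $t$. The elementary bound on the error of this replacement is $\cO(Ft^3)$.

\medskip

For random Schr\"odinger operators, the response is well understood when $F\to0$ is taken first \cite{BGKS,KLM,BPH}. Beyond this order of limits, Kubo's formula has been justified for gapped systems (see \cite{BDF} and the review \cite{HT}), for the Hall conductance in a mobility gap \cite{DEF}, and for certain gapless one-dimensional systems \cite{PS}. None of these has a resistive bulk current. Dissipative transport has been treated with the help of reservoirs \cite{JOP,DFS}. For classical particles, see \cite{CELS} with a thermostat and \cite{CD} without one.

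At zero field, the Anderson model obeys a Boltzmann equation for $t\sim\lambda^{-2}$ \cite{EY,Chen}. It is diffusive up to times $\lambda^{-2-\kappa}$ by the works of Erd\H{o}s, Salmhofer and Yau \cite{ESY} and of Black, Drogin and Hern\'andez \cite{BDH}; see also \cite{Fu} for block models. A recent preprint \cite{OAI} obtains absolutely continuous spectrum at fixed small $\lambda$. These results do not concern the dynamics in a field.

\medskip

Our main result (Theorem \ref{thm:main}) computes $\jb(t)$ as $\lambda\to0$ in the diffusive window $\lambda^{-2}\ll t\le\lambda^{-2-\kappa_0}$. In terms of the \emph{Joule time} $t_J:=\lambda^2/F^2$, it reads
\begin{equation}\label{eq:informal}
\frac{\lambda^2\jb(t)}{F}\approx
\begin{cases}
-\int\sigma(E)f'(E)\dif E&\text{for } t\ll t_J,\\
\Sigma(t/t_J)&\text{for } t\sim t_J,\\
0&\text{for } t\gg t_J .
\end{cases}
\end{equation}
The first line is the value given by Kubo's formula (Corollary \ref{cor:kubo}), with the explicit Drude conductivity $\sigma>0$. The function $\Sigma$ is determined by the occupation numbers $f_s(E)$ at time $st_J$, which we show to solve
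\begin{equation}\label{eq:heat}
\rho(E)\,\partial_sf_s=\partial_E\big(\sigma(E)\,\partial_Ef_s\big),\qquad f_0=f,
\end{equation}
where $\rho$ is the density of states. Equation \eqref{eq:heat} is known in semiconductor theory as a diffusion limit of the Boltzmann equation \cite{BD}, and energy diffusion in driven quantum systems was predicted by Wilkinson \cite{Wilk}.

For $F=\lambda^{2+\kappa_0/4}$, say, all three regimes lie inside our window, and the first one extends over many Bloch periods $2\pi/F$. It thus includes $1/t\ll F$, the order of limits singled out as the physical one in \cite[Section 1.2]{DEF}. To our knowledge, this is the first justification of Kubo's formula in this regime for a resistive current in a closed quantum system, and the first derivation of \eqref{eq:heat} from a Schr\"odinger equation with static disorder. It is a weak coupling result: the problem at fixed $\lambda$ is not solved here, and we do not optimize $\kappa_0$.

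\medskip

The proof has a parallel in the analysis of the Loschmidt echo by Erd\H{o}s, Henheik and Kolupaiev \cite{EHK}. They compare two deformations of the same random matrix through a two-resolvent law with denominator $1-\langle M_1M_2\rangle$. Since $\langle|M_j|^2\rangle\le1$, the real part of this denominator is a sum of squares, and the resulting decay rate is quadratic in the difference of the deformations. Transport is an echo problem as well, because
\[
\sum_x\ee^{\ii px_1}|U_t(x,0)|^2=\big\langle\delta_0,\ee^{\ii tH_F}\ee^{-\ii tH_F^p}\delta_0\big\rangle,\qquad H_F^p:=\ee^{\ii pX}H_F\ee^{-\ii pX},
\]
and $H_F$, $H_F^p$ are two deformations of the same random potential. In a field, the local energy changes with the position, so different $p$ are coupled. The number $\langle M_1M_2\rangle$ corresponds to an operator $P$ on functions of the energy, the bound $\langle|M|^2\rangle\le1$ to $\|P\|\le1$, and the sum of squares to a Dirichlet form. Our main new estimate, Proposition \ref{prop:stab}, bounds this form uniformly up to the band edges and identifies its limit, the form of \eqref{eq:heat}.

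The probabilistic input in Sections \ref{sec:apriori}--\ref{sec:expansion} follows the strategy of \cite{BDH}, which combines $\ell^p\to\ell^q$ resolvent bounds with the $T$-equation of \cite{EKYY}. We give full proofs, since we need it in a field, at all energies and for non-Gaussian potentials. The limit in Section \ref{sec:limit} is taken by the usual energy method of homogenization.

\subsection*{Notations}
Constants $c,C>0$ may depend on $d$, on the law of the potential, on a small exponent $\kappa>0$ and on fixed test functions. We write $a\lesssim b$ for $a\le Cb$. We write $a\preceq b$, or $a=\cO_\preceq(b)$, if $|a|\lesssim\lambda^{-C_0\kappa}b$ with $C_0$ \emph{independent} of $\kappa$. A quantity is \emph{negligible} if it is $\cO(\lambda^D)$ for every $D$, and an event has \emph{very high probability} if its complement has negligible probability. The norm of $\ell^p$ is $\|\cdot\|_p$, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. By $J_n$ we denote the Bessel functions.

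\section{Main results}

Let $d\ge3$, $(H_0\psi)(x):=\sum_{|y-x|=1}\psi(y)$ and $(X\psi)(x):=x_1\psi(x)$.

\begin{assumption}[Potential]\label{ass:V}
The $V_x$, $x\in\Z^d$, are i.i.d.\ real random variables with $\E V_x=0$, $\E V_x^2=1$ and $|V_x|\le C_V$.
\end{assumption}

For a bounded random operator $A$ that is covariant under lattice translations, we set $\tau(A):=\E\langle\delta_0,A\delta_0\rangle$. By the ergodic theorem, this is almost surely the trace per unit volume.

Let $I:=(-2d,2d)$, and let $\rho$ and $\rho_\perp$ be the densities of states of the adjacency operators of $\Z^d$ and $\Z^{d-1}$. With $w=w(\epsilon):=\sqrt{4-\epsilon^2}$, we have the first of the following formulas and define $\sigma$ on $I$ by the second:
\begin{equation}\label{eq:sigma}
\rho(E)=\frac1\pi\int_{-2}^2\frac{\rho_\perp(E-\epsilon)}{w}\dif\epsilon,\qquad
\sigma(E):=\frac1{2\pi^2\rho(E)}\int_{-2}^2\rho_\perp(E-\epsilon)\,w\dif\epsilon .
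\end{equation}
Thus $\sigma$ is the squared velocity, integrated over the Fermi surface and divided by the scattering rate $2\pi\rho$. Since $\rho_\perp\in L^q$ for all $q<\infty$, both $\rho$ and $\sigma$ are bounded, continuous and positive on $I$. Moreover, $\pi\sigma\le2$.

Let $L\ge0$ be the self-adjoint operator on $L^2(I,\rho\dif E)$ associated with the closed form
\[
\cQ(g,u):=\int_I\sigma g'u'\dif E,\qquad \mathrm{Dom}\,\cQ:=\{u\in L^2(I,\rho\dif E)\cap H^1_{\rm loc}(I):\cQ(u,u)<\infty\}.
\]
Restrictions of $C_c^\infty(\R)$ functions are a form core: truncate the values of $u$, make it constant near $\pm2d$, and mollify. The function $f_s:=\ee^{-sL}f$ solves \eqref{eq:heat} with no flux through the band edges.

\begin{theorem}[Current and heating in a constant field]\label{thm:main}
There is $\kappa_0=\kappa_0(d)>0$ such that the following holds under Assumption \ref{ass:V}. Let $f,g\in C^\infty(\R)$ be real. Let $\lambda\to0$, with $F=F(\lambda)>0$ and $t=t(\lambda)$ such that
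\begin{equation}\label{eq:regime}
\lambda^2t\to\infty,\qquad t\le\lambda^{-2-\kappa_0},\qquad F^2t/\lambda^2\to\theta\in[0,\infty).
\end{equation}
\begin{itemize}
\item[(i)] \textnormal{[Current]} The mean current \eqref{eq:current} satisfies
\[
\frac{\lambda^2\jb(t)}F\longrightarrow\Sigma(\theta):=-\int_0^1\int_I\sigma(E)f'_{\theta s}(E)\dif E\dif s .
\]
\item[(ii)] \textnormal{[Joule heating]} The state \eqref{eq:state} satisfies
\begin{equation}\label{eq:heating}
\frac{\lambda^2}{F^2t}\,\tau\big(g(H)(\varrho_t-\varrho_0)\big)\longrightarrow-\int_0^1\cQ(g,f_{\theta s})\dif s .
\end{equation}
In particular, $\tau(g(H)\varrho_t)\to\int_I\rho\,gf_\theta\dif E$.
\end{itemize}
\end{theorem}

The two parts are related by the energy balance. Put $\alpha_t(A):=U_t^*AU_t$. Then $\frac{\mathrm d}{\mathrm dt}\alpha_t(H)=F\alpha_t(v)$, so
\begin{equation}\label{eq:balance}
Ft\,\jb(t)=\tau\big(H(\varrho_t-\varrho_0)\big).
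\end{equation}
Hence (i) is the case $g(E)=E$ of (ii). The identity \eqref{eq:balance} also gives $|\lambda^2\jb(t)/F|\lesssim t_J/t$ for all times, which is the third line of \eqref{eq:informal}.

There is no lower bound on $F$ in \eqref{eq:regime}. This lets us compare the true current with the linear response coefficient of the same sample at the same time,
\[
\sigma^{\rm Kubo}(t):=\frac1t\int_0^t\int_0^{t'}\tau\big(\ee^{\ii sH}v\,\ee^{-\ii sH}\,\ii[X,f(H)]\big)\dif s\dif t' .
\]

\begin{corollary}[Range of validity of Kubo's formula]\label{cor:kubo}
Assume the conditions of Theorem \ref{thm:main} and $f'<0$ on $I$. Then $\lambda^2\sigma^{\rm Kubo}(t)\to\Sigma(0)\in(0,\infty)$ and
\[
\frac{\jb(t)}{F\sigma^{\rm Kubo}(t)}\longrightarrow\frac{\Sigma(\theta)}{\Sigma(0)} .
\]
The limit equals one for $\theta=0$. It differs from one for all $\theta$ outside a discrete subset of $(0,\infty)$.
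\end{corollary}

\begin{proof}
We have $\frac{\mathrm d}{\mathrm dt}\varrho_t=FU_t\,\ii[X,f(H)]U_t^*$. Also $\tau(v\varrho_0)=0$, because $v$ has imaginary and $f(H)$ real entries. Thus $\jb(t)/F$ is given by the formula for $\sigma^{\rm Kubo}(t)$ with $\alpha_s(v)$ in place of $\ee^{\ii sH}v\ee^{-\ii sH}$. By Duhamel's formula these two operators differ by $\cO(Fs^2)$, so $|\jb(t)/F-\sigma^{\rm Kubo}(t)|\lesssim Ft^3$. Applying Theorem \ref{thm:main} once with the field $t^{-3}$ and once with the given field yields both limits. Finally, $\Sigma(\theta)=\theta^{-1}\int_I\rho E(f_\theta-f)\dif E$ is real-analytic on $(0,\infty)$ and tends to zero at infinity, so it is not identically $\Sigma(0)$.
\end{proof}

The heating law extends to zero temperature.

\begin{corollary}[Fermi projection]
Assume \eqref{eq:regime} with $\theta>0$, and let $f=\mathbf 1_{(-\infty,\mu]}$. Then $\tau(g(H)\varrho_t)\to\int_I\rho\,gf_\theta\dif E$ for smooth $g$, and $\lambda^2\jb(t)/F\to\theta^{-1}\int_I\rho E(f_\theta-f)\dif E$.
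\end{corollary}

\begin{proof}
Replace $f$ by a smooth $\tilde f$. As $\alpha_t$ preserves $\tau$ (see Section \ref{sec:reduction}), this changes $\tau(g(H)\varrho_t)$ by at most $C\tau((f-\tilde f)^2(H))^{1/2}$. The latter tends to $C\|f-\tilde f\|_{L^2(\rho)}$, since $\|H-H_0\|\to0$ and $\rho$ has no atoms. Now let $\tilde f\to f$ in $L^2(\rho)$, and use that $\ee^{-\theta L}$ is a contraction. The second claim follows from \eqref{eq:balance}.
\end{proof}

Section \ref{sec:proof} proves Theorem \ref{thm:main} from two propositions, which are established in Sections \ref{sec:stab} and \ref{sec:law}. Appendix \ref{app} contains the estimates on the free dynamics.

\section{Energy diffusion: Proof of Theorem \ref{thm:main}}\label{sec:proof}

Since $H$ is bounded, we may assume $f,g\in C_c^\infty(\R)$. We fix a small $\kappa=\kappa(d)>0$ and set $\kappa_0:=\kappa/2$. The time will be replaced by a spectral parameter $z=E+\ii\eta$. In the kinetic units $\tF:=F/\lambda^2$ and $\te:=\eta/\lambda^2$, we work along sequences with
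\begin{equation}\label{eq:regime2}
\lambda\to0,\qquad \lambda^\kappa\le\te\to0,\qquad \tF^2/\te\to2\nu\in[0,\infty).
\end{equation}
In particular $\tF\to0$, and we may assume $F\le\lambda^2$.

The proof has four steps. We express the absorbed energy through two resolvents, state a law for their product, describe its stability operator, and pass to the limit.

\subsection{Step (i): From the absorbed energy to two resolvents}\label{sec:reduction}

The functional $\tau$ is a trace on the bounded covariant operators. The unitary $\ee^{-\ii tFX}U_t$ is covariant, and conjugation by $\ee^{\ii tFX}$ preserves covariance and $\tau$. Hence $\alpha_t$ is a group of $\tau$-preserving automorphisms. The number $\tau(g(H)\alpha_t(f(H)))$ is real. Since $H$ and $X$ are real matrices, complex conjugation shows that it is even in $t$. Therefore
\begin{equation}\label{eq:polar}
\tau\big(g(H)(\varrho_t-\varrho_0)\big)=-\tfrac12\tau\Big(\big(\alpha_t(g(H))-g(H)\big)\big(\alpha_t(f(H))-f(H)\big)\Big).
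\end{equation}
By polarization, it suffices to study
\[
k(t):=F^{-1}\tau\Big(\big(\alpha_t(f(H))-f(H)\big)^2\Big)^{1/2}=F^{-1}\big(\E\|[f(H),U_t]\delta_0\|^2\big)^{1/2}.
\]
This function is even and subadditive. Let $G=G(z):=(H_F-z)^{-1}$, and for $y\in\Z$ define
\[
\Theta_y(E):=\delta_{y0}+\lambda^2\sum_{x:\,x_1=y}\E|G_{0x}(E+\ii\eta)|^2,\qquad
\nabla_y\zeta(E):=\frac{\zeta(E+Fy)-\zeta(E)}{\tF}.
\]

\begin{lemma}[Reduction]\label{lem:red}
We have
\[
\lambda\eta\Big(\int_0^\infty\ee^{-2\eta t}k(t)^2\dif t\Big)^{1/2}
=\Big(\frac{\te^2}{2\pi}\int_\R\sum_y\Theta_y(\nabla_yf)^2\dif E\Big)^{1/2}+\cO(\lambda\sqrt\eta).
\]
\end{lemma}

\begin{proof}
Write $f(E)=\int\hat f(s)\ee^{\ii sE}\dif s$. The unitary $\ee^{\ii sFX}\ee^{\ii sH_F}$ has the time-dependent generator $\ee^{\ii sFX}H\ee^{-\ii sFX}=H+\cO(F|s|)$. Hence it differs from $\ee^{\ii sH}$ by $\cO(Fs^2)$ in norm. Taking adjoints, the same holds for $\ee^{\ii sH_F}\ee^{\ii sFX}$. We use the first approximation in $f(H)U_t$ and the second in $U_tf(H)$. Up to an error $\cO(1)$ in $\ell^2$, the vector $F^{-1}[f(H),U_t]\delta_0$ then equals
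\[
\Psi_t(x):=\int\varphi_x(s)\,U_{t-s}(x,0)\dif s,\qquad \varphi_x(s):=\hat f(s)\frac{\ee^{\ii sFx_1}-1}F .
\]
Let $\chi(t):=\ee^{-\eta t}\mathbf 1_{t\ge0}$, and define $\tilde\Psi_t$ by inserting $\chi(t-s)$ into this integral. Note that $|\varphi_x(s)|\le|x_1||s\hat f(s)|$ and $\|XU_t\delta_0\|\le2|t|$. Minkowski's inequality gives
\[
\Big(\int_\R\|\chi(t)\Psi_t-\tilde\Psi_t\|^2\dif t\Big)^{1/2}
\le2\int|s\hat f(s)|\Big(\int_\R|\chi(t+s)-\chi(t)|^2t^2\dif t\Big)^{1/2}\dif s\lesssim\eta^{-1/2}.
\]
Here we used that $|\chi(t+s)-\chi(t)|$ vanishes for $t<-|s|$, is at most one for $|t|\le|s|$, and is at most $\eta|s|\ee^{-\eta(t-|s|)}$ for $t>|s|$. The earlier $\cO(1)$ error also contributes $\cO(\eta^{-1/2})$. Finally,
\[
\int_\R\ee^{\ii Et}\tilde\Psi_t(x)\dif t=-\ii\,\frac{f(E+Fx_1)-f(E)}F\,G_{x0}(E+\ii\eta).
\]
The claim follows from Plancherel's theorem and $G=G^T$.
\end{proof}

\subsection{Step (ii): Two-resolvent law in a field}

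Let $m(z):=\E G_{00}(z)$. By translation invariance of the law of $V$, we have $\E G_{xx}(z)=m(z+Fx_1)$. We approximate $G$ by the deterministic operator
\[
M=M(z):=\big(H_0-FX-z-\lambda^2m(z+FX)\big)^{-1},
\]
and set
\[
\gamma(E):=\te+\Im m(E+\ii\eta),\qquad p_y(E):=\lambda^2\sum_{x:\,x_1=y}|M_{0x}(E+\ii\eta)|^2 .
\]
The Ward identities for $G$ and $M$, and the symmetry $M=M^T$, give
\begin{equation}\label{eq:ward}
\te\sum_y\Theta_y=\gamma,\qquad \sum_yp_y(E)\gamma(E+Fy)=\Im M_{00},\qquad p_{-y}(E+Fy)=p_y(E).
\end{equation}
The free Green function $m_0(z):=(H_0-z)^{-1}_{00}=\ii\int_0^\infty\ee^{\ii zt}J_0(2t)^d\dif t$ is bounded and uniformly continuous on the closed upper half-plane, with $\Im m_0(E)=\pi\rho(E)$.

\begin{proposition}[Two-resolvent law]\label{prop:law}
Assume \eqref{eq:regime2} with $\kappa$ small enough.
\begin{itemize}
\item[(a)] Uniformly in $E\in\R$, we have $|m-M_{00}|\le\te$ and $m(E+\ii\eta)\to m_0(E)$.
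\item[(b)] For every $\delta>0$ and $\mathrm{dist}(E,I)\ge\delta$, we have $\|G\delta_0\|+\|M\delta_0\|\le C_\delta/(1+|E|)$.
\item[(c)] For $n\in\Z$,
\begin{equation}\label{eq:ladder}
\Theta_n(E)=\delta_{n0}+\sum_yp_y(E)\,\Theta_{n-y}(E+Fy)+r_n(E),
\end{equation}
where $\int_\R\sum_n(1+\lambda^2|n|)^2|r_n|\dif E\preceq\lambda^{1/7}$.
\end{itemize}
\end{proposition}

We also use the Combes--Thomas bound. For $R\in\{G,M\}$, every $y\in\Z^d$ and every admissible potential,
\begin{equation}\label{eq:CT}
\big\|\ee^{\pm c\eta|\cdot-y|}R\,\ee^{\mp c\eta|\cdot-y|}\big\|\le\frac2\eta,\qquad
|R_{0x}|\lesssim\frac{\ee^{-c\eta|x|}}{\eta^2(1+|E|)} .
\end{equation}
Indeed, $R=(H_0+D)^{-1}$ with $D$ diagonal and $\Im D\le-\eta$, and the conjugation changes $H_0$ by at most $\eta/2$ in norm. The second bound follows from the first if $|E|\le C/\eta$. Otherwise we use $D_0R_{0x}=\delta_{0x}-\sum_{|y|=1}R_{yx}$ and $|D_0|\ge|E|/2$.

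\subsection{Step (iii): The stability operator}

The stability operator of \eqref{eq:ladder} is $1-P$, where $(P\zeta)(E):=\sum_yp_y(E)\zeta(E+Fy)$. Define the \emph{conductances} and their Dirichlet form by
\[
\cc_y(E):=\gamma(E)p_y(E)\gamma(E+Fy),\qquad \cD(\zeta,u):=\int_\R\sum_y\cc_y\,\nabla_y\zeta\,\nabla_yu\dif E .
\]
By \eqref{eq:ward}, $\cc_y(E)$ is invariant under the \emph{reversal} $(E,y)\mapsto(E+Fy,-y)$. For real $\zeta\in L^2(\R)$ we therefore have
\begin{equation}\label{eq:squares}
\langle\gamma\zeta,(1-P)\gamma\zeta\rangle=\int_\R\gamma(\gamma-\Im M_{00})\zeta^2\dif E+\frac{\tF^2}2\cD(\zeta,\zeta).
\end{equation}
This is analogous to the sum of squares in the proof of \cite[Lemma 5.1]{EHK}. Both terms are non-negative by Proposition \ref{prop:law}(a).

Jump lengths are measured in units of the mean free path. For $\xi\in\R$ and $y=\lfloor\xi/\lambda^2\rfloor$ we put $\hat\cc(E,\xi):=\lambda^{-2}\cc_y(E)$ and $\hat\nabla\zeta(E,\xi):=\nabla_y\zeta(E)$, so that $\cD(\zeta,u)=\iint\hat\cc\,\hat\nabla\zeta\,\hat\nabla u$. The limit of $\hat\cc$ will be
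\[
\hat\cc_0(E,\xi):=\pi^2\rho(E)^2\int_{-2}^2\frac{\rho_\perp(E-\epsilon)}{w^2}\,\ee^{-2\pi\rho(E)|\xi|/w}\dif\epsilon\quad\text{for } E\in I,
\]
extended by zero. From \eqref{eq:sigma} we compute, for $E\in I$,
\begin{equation}\label{eq:moments}
\int_\R\hat\cc_0\dif\xi=\pi^2\rho^2,\qquad \int_\R\xi^2\hat\cc_0\dif\xi=\pi\sigma .
\end{equation}

\begin{proposition}[Stability bound and limit of the form]\label{prop:stab}
Assume \eqref{eq:regime2} with $\kappa$ small enough, and let $\zeta$ be real with $\zeta'\in C_c^\infty(\R)$.
\begin{itemize}
\item[(a)] For small $\lambda$, uniformly in $\zeta$, we have $\cD(\zeta,\zeta)\le4\|\zeta'\|_{L^2(\R)}^2$.
\item[(b)] We have $\hat\cc\to\hat\cc_0$ in $L^1(\R^2)$. On each compact subset of $I\times\R$, $\hat\cc$ is eventually bounded below by a positive constant.
\item[(c)] We have $\hat\cc^{1/2}\,\hat\nabla\zeta\to\hat\cc_0^{1/2}\,\xi\zeta'(E)$ in $L^2(\R^2)$.
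\end{itemize}
\end{proposition}

\subsection{Step (iv): Passage to the limit}\label{sec:limit}

\begin{lemma}[Limit of the two-resolvent integral]\label{lem:hom}
Under \eqref{eq:regime2},
\[
\te^2\int_\R\sum_y\Theta_y(\nabla_yf)^2\dif E\longrightarrow\pi\,\cQ\big(f,(1+\nu L)^{-1}f\big).
\]
\end{lemma}

\begin{proof}
\underline{Part (1): Energy identities.} By \eqref{eq:ward}, $\mu_y:=\te\Theta_y/\gamma\le\Theta_y$ is a probability distribution on $\Z$. Put
\[
a_j:=\sum_y\mu_y(\nabla_yf)^j\quad(j=1,2),\qquad u:=f+\tF a_1=\sum_y\mu_y\,f(\cdot+Fy).
\]
Then $\|u\|_\infty\le\|f\|_\infty$. We have $|\nabla_yf|\lesssim\lambda^2|y|$, and by \eqref{eq:CT} the terms with $|y|>\lambda^{-2-2\kappa}$ are negligible. Hence $\|a_j\|_\infty\preceq1$. Also $a_j$ and $\sum_y\cc_y$ are integrable in $E$ by \eqref{eq:CT}, so all integrals below converge absolutely.

Multiply \eqref{eq:ladder} by $\te\gamma(\nabla_nf)^j$ for $j=0,1,2$, and sum over $n$. Since $\nabla_nf(E)=\nabla_yf(E)+\nabla_{n-y}f(E+Fy)$, we get
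\begin{align*}
\gamma^2&=\te\gamma+\sum_y\cc_y+\mathcal E_0,\\
\gamma^2a_1&=\sum_y\cc_y\big[\nabla_yf+a_1(\cdot+Fy)\big]+\mathcal E_1,\\
\gamma^2a_2&=\sum_y\cc_y\big[(\nabla_yf)^2+2\nabla_yf\;a_1(\cdot+Fy)+a_2(\cdot+Fy)\big]+\mathcal E_2,
\end{align*}
with $\|\mathcal E_j\|_{L^1}\preceq\lambda^{1/7}$. We use the first equation to eliminate $\gamma^2$ from the other two. We integrate the second against a bounded function $\zeta$ and the third against $1$, and symmetrize under the reversal. As $\nabla_yu=\nabla_yf+a_1(\cdot+Fy)-a_1$, this gives
\begin{align}
\te\int\gamma a_1\zeta\dif E&=-\frac{\tF}2\cD(u,\zeta)+\cO_\preceq\big(\lambda^{1/7}\|\zeta\|_\infty\big),\label{eq:weak}\\
\te^2\int\sum_y\Theta_y(\nabla_yf)^2\dif E=\te\int\gamma a_2\dif E&=\cD(u,f)+o(1).\label{eq:target}
\end{align}
The choice $\zeta=a_1$ in \eqref{eq:weak} yields $\cD(u,u)+2\te\int\gamma a_1^2=\cD(u,f)+o(1)$. By Cauchy--Schwarz and Proposition \ref{prop:stab}(a),
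\begin{equation}\label{eq:energy}
\cD(u,u)\lesssim1,\qquad \int\gamma(u-f)^2\dif E\lesssim\tF^2/\te .
\end{equation}

\underline{Part (2): Compactness.} Along a subsequence, $u\to u_0$ weakly-$*$ in $L^\infty(\R)$. Moving the difference quotient onto a test function shows that $\hat\nabla u\to\xi u_0'$ in distributions. By \eqref{eq:energy} and the lower bound in Proposition \ref{prop:stab}(b), this convergence holds weakly in $L^2_{\rm loc}(I\times\R)$. In particular, $u_0\in H^1_{\rm loc}(I)$.

The functions $\hat\cc^{1/2}\hat\nabla u$ are bounded in $L^2(\R^2)$, and $\hat\cc^{1/2}\to\hat\cc_0^{1/2}$ in $L^2$. Hence $\hat\cc^{1/2}\hat\nabla u\to\hat\cc_0^{1/2}\xi u_0'$ weakly in $L^2(I\times\R)$. By \eqref{eq:moments}, $u_0\in\mathrm{Dom}\,\cQ$. The strong limit in Proposition \ref{prop:stab}(c) vanishes for $E\notin I$, so
\begin{equation}\label{eq:formlimit}
\cD(u,\zeta)\to\pi\cQ(u_0,\zeta)\qquad\text{for all }\zeta\in C_c^\infty(\R).
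\end{equation}

\underline{Part (3): Identification.} Recall that $\gamma\to\pi\rho$ uniformly. If $\nu=0$, then \eqref{eq:energy} gives $u_0=f$ on $I$. If $\nu>0$, then $\tF\gtrsim\lambda^{\kappa/2}$, so we may divide \eqref{eq:weak} by $\tF$. In the limit,
\[
\int_I\rho\,(u_0-f)\zeta\dif E+\nu\cQ(u_0,\zeta)=0\qquad\text{for all }\zeta\in C_c^\infty(\R).
\]
These $\zeta$ are a form core. In both cases $u_0=(1+\nu L)^{-1}f$ on $I$, whatever the subsequence. We conclude by \eqref{eq:target} and \eqref{eq:formlimit} with $\zeta=f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\cK(s):=\lambda^2k(st)^2/t$. For fixed $q>0$, the choice $\eta=q/(2t)$ satisfies \eqref{eq:regime2} with $\nu=\theta/q$. Lemmas \ref{lem:red} and \ref{lem:hom} give
\begin{equation}\label{eq:laplace}
\int_0^\infty\ee^{-qs}\cK(s)\dif s\longrightarrow\frac2q\,\cQ\big(f,(q+\theta L)^{-1}f\big).
\end{equation}
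The limit is the Laplace transform of $\cK_0(s):=2\int_0^s\cQ(f,f_{\theta s'})\dif s'$, and it is at most $2q^{-2}\cQ(f,f)$.

Since $\sqrt\cK$ is even and subadditive, $\cK(s)\le2\cK(s+s')+2\cK(s')$. We average over $s'\in[0,\delta]$ and use \eqref{eq:laplace} with $q=1/\delta$:
\[
\sup_{s\le\delta}\cK(s)\le\frac4\delta\int_0^{2\delta}\cK(s)\dif s\le\frac{4\ee^2}\delta\int_0^\infty\ee^{-s/\delta}\cK(s)\dif s\le C\delta+o(1).
\]
By subadditivity again, the functions $\sqrt\cK$ are asymptotically equicontinuous and bounded by $C(1+s)$. So every subsequence has a further subsequence converging locally uniformly. By \eqref{eq:laplace} and uniqueness of the Laplace transform, the limit of $\cK$ is $\cK_0$. Taking $s=1$, polarizing, and using \eqref{eq:polar}, we obtain \eqref{eq:heating}.

The last claim in (ii) follows from $\tau(g(H)\varrho_0)\to\int\rho gf$ and $\frac{\mathrm d}{\mathrm ds}\int\rho gf_s=-\cQ(g,f_s)$. Part (i) follows from \eqref{eq:balance}.
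\end{proof}

\section{The stability operator: Proof of Proposition \ref{prop:stab}}\label{sec:stab}

This section is deterministic and uses only parts (a) and (b) of Proposition \ref{prop:law}. Let $h$ be the adjacency operator of $\Z$. For fixed $E$ and for $\epsilon\in\R$, define on $\ell^2(\Z)$
\[
M^\epsilon:=\big(h-\mathrm{diag}(z_y)\big)^{-1},\qquad z_y:=\epsilon+\ii\eta+Fy+\lambda^2m(E+Fy+\ii\eta).
\]
Then $\Im z_y=\lambda^2\gamma_y$ with $\gamma_y:=\gamma(E+Fy)$. The Fourier transform in $x_2,\dots,x_d$ gives
\begin{equation}\label{eq:fiber}
p_{b-a}(E+Fa)=\lambda^2\int\rho_\perp(E-\epsilon)\,|M^\epsilon_{ab}|^2\dif\epsilon,\qquad a,b\in\Z .
\end{equation}

\subsection{The uniform bound: Proof of part (a)}

The right side of \eqref{eq:squares} is non-negative and $\gamma\ge\te$, so $P\le1$ on $L^2(\R)$.

Let $Z:=\mathrm{diag}(\zeta(E+Fy))$, $\Gamma:=\mathrm{diag}(\lambda^2\gamma_y)$ and $T:=[Z,h]$, which has finite rank. We have $[Z,M^\epsilon]=-M^\epsilon TM^\epsilon$ and $M^\epsilon\Gamma(M^\epsilon)^*=(M^\epsilon)^*\Gamma M^\epsilon=\Im M^\epsilon$. Therefore
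\[
\big\|\Gamma^{1/2}[Z,M^\epsilon]\Gamma^{1/2}\big\|_{\rm HS}^2=\mathrm{Tr}\big(\Im M^\epsilon\,T\,\Im M^\epsilon\,T^*\big)\le\sum_{a,b}t_at_b|M^\epsilon_{ab}|^2,\qquad t_a:=\sum_{a'}|T_{aa'}| .
\]
The last step uses $2|M^\epsilon_{ab}M^\epsilon_{a'b'}|\le|M^\epsilon_{ab}|^2+|M^\epsilon_{a'b'}|^2$ and the symmetry of $M^\epsilon$ and of $(|T_{aa'}|)$. Moreover, $t_a\le F\beta(E+Fa)$, where $\beta(E):=F^{-1}\int_{-F}^F|\zeta'(E+s)|\dif s$.

We integrate over $\epsilon$ as in \eqref{eq:fiber}, and then over $E\in[0,F]$, which turns the sum over $a$ into an integral over $\R$. Both sides carry the factor $F^2=\lambda^4\tF^2$, and we obtain
\begin{equation}\label{eq:beta}
\cD(\zeta,\zeta)\le\langle\beta,P\beta\rangle\le\|\beta\|_{L^2}^2\le4\|\zeta'\|_{L^2}^2 .
\end{equation}
\qed

\subsection{Limit of the conductances: Proof of part (b)}

The vector $\psi:=M^\epsilon\delta_0$ solves $\psi_{y+1}+\psi_{y-1}-z_y\psi_y=\delta_{y0}$. Multiplying by $\bar\psi_y$, taking imaginary parts and summing gives the flux identities
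\begin{equation}\label{eq:flux}
\Phi_y:=\lambda^2\sum_{y'>y}\gamma_{y'}|\psi_{y'}|^2=-\Im(\bar\psi_y\psi_{y+1})\quad(y\ge0),\qquad \lambda^2\sum_y\gamma_y|\psi_y|^2=\Im\psi_0 .
\end{equation}
All arguments for $y\ge0$ below apply equally to $y\le0$.

\begin{lemma}[Outgoing wave]\label{lem:wave}
Uniformly for $(E,\epsilon,\xi)$ in compact subsets of $I\times(-2,2)\times\R$, and with $y=\lfloor\xi/\lambda^2\rfloor$,
\[
|\psi_y|^2=w^{-2}\ee^{-2\pi\rho(E)|\xi|/w}+o(1).
\]
\end{lemma}

\begin{proof}
Fix a large $\Xi$ and consider $|y|\le2\Xi\lambda^{-2}+1$. Constants will not depend on $\Xi$. In this range $Fy\to0$, so Proposition \ref{prop:law}(a) gives
\[
z_y=z_y^*+o(\lambda^2),\qquad z_y^*:=\epsilon+Fy+\lambda^2m_0(E),\qquad \gamma_y=\pi\rho(E)+o(1).
\]
Let $\omega_y$ be the root of $\omega+\omega^{-1}=z_y^*$ in the unit disk. Then
\[
\omega_y=\tfrac12(\epsilon-\ii w)+o(1),\qquad |\omega_y|\le1-c\lambda^2,\qquad |\omega_y-\omega_{y-1}|\lesssim F=o(\lambda^2).
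\]
By the equation for $\psi$, the incoming amplitude $b_y:=\psi_{y+1}-\omega_y\psi_y$ satisfies
\begin{equation}\label{eq:rec}
b_{y-1}=\omega_yb_y+o(\lambda^2)\big(|\psi_y|+|\psi_{y-1}|\big),\qquad y\ge1 .
\end{equation}
By \eqref{eq:flux}, the sum of $\lambda^2|\psi_y|^2$ over our range is at most $C|\psi_0|$. Hence $|b_Y|^2\le C|\psi_0|/\Xi$ for some $Y\in[\Xi\lambda^{-2},2\Xi\lambda^{-2}]$. Iterating \eqref{eq:rec} down from $Y$ and using Cauchy--Schwarz, we find
\[
|b_y|\le\big(C\Xi^{-1/2}+o(1)\big)|\psi_0|^{1/2},\qquad 0\le y\le Y .
\]
As $\Xi$ is arbitrary, $b_y=o(|\psi_0|^{1/2})$ for bounded $\xi\ge0$.

Together with the same bound on the negative half-line, the equation at $y=0$ becomes $(2\omega_0-z_0)\psi_0=1+o(|\psi_0|^{1/2})$. Since $2\omega_0-z_0\to-\ii w$, we get $|\psi_0|\to1/w$.

Next, $\Phi_y=-\Im\omega_y\,|\psi_y|^2-\Im(\bar\psi_yb_y)$ and $\Phi_y\le|\psi_0|$. So $\psi_y$ is bounded and $\Phi_y=\frac w2|\psi_y|^2+o(1)$. The definition of $\Phi_y$ now gives
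\[
\Phi_y=\frac1{2w}-\frac{2\pi\rho(E)}w\,\lambda^2\sum_{0<y'\le y}\Phi_{y'}+o(1).
\]
The discrete Gronwall inequality finishes the proof.
\end{proof}

By \eqref{eq:fiber}, Lemma \ref{lem:wave} and Fatou's lemma, $\liminf\hat\cc\ge\hat\cc_0$ pointwise. On the other hand,
\[
\int\hat\cc\dif\xi=\gamma\,\Im M_{00}\longrightarrow\pi^2\rho^2=\int\hat\cc_0\dif\xi .
\]
The left side is at most $C/(1+E^2)$, by Proposition \ref{prop:law}(a),(b) and $\Im M_{00}\lesssim\lambda^2\|M\delta_0\|^2$. Thus $\iint\hat\cc\to\iint\hat\cc_0$. Since $(\hat\cc_0-\hat\cc)_+\to0$ in $L^1$ by dominated convergence, we get $\hat\cc\to\hat\cc_0$ in $L^1(\R^2)$.

For a compact $I'\subset I$ there is $\delta>0$ with $\inf_{E\in I'}\int_{-2+\delta}^{2-\delta}\rho_\perp(E-\epsilon)\dif\epsilon>0$. The lower bound on $\hat\cc$ then follows from the uniformity in Lemma \ref{lem:wave}. \qed

\subsection{Convergence of gradients: Proof of part (c)}

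By part (a) and $\pi\sigma\le2$, both sides of (c) have $L^2$ norm at most $2\|\zeta'\|_{L^2}$. By density we may assume that $\zeta'$ vanishes near $\pm2d$. By linearity, two cases remain.

\smallskip
\noindent\underline{Outside the band.} Let $\zeta'$ be supported outside $\bar I$. By \eqref{eq:beta} and Proposition \ref{prop:law}(b),
\[
\cD(\zeta,\zeta)\le\|\beta\|_\infty\int\beta(E)\,\lambda^2\|M(E+\ii\eta)\delta_0\|^2\dif E\to0,
\]
as required.

\smallskip
\noindent\underline{Inside the band.} Let $\zeta'$ be supported in the interior of a compact interval $I'\subset I$, so that $\gamma\ge c$ on $I'$. Let $E,\epsilon\in\R$ be arbitrary. If $y\ge1$ and both $E+Fy$ and $E+F(y+1)$ lie in $I'$, then \eqref{eq:flux} gives
\[
\Phi_{y+1}\le\Phi_y\le|\psi_y||\psi_{y+1}|\le C\lambda^{-2}(\Phi_{y-1}-\Phi_{y+1}).
\]
Hence $\Phi_{y+1}\le(1-c\lambda^2)\Phi_{y-1}$.

If $y>0$ and $|\nabla_y\zeta(E)|>R\ge1$, then at least $cR\lambda^{-2}$ consecutive points $E+Fy'$ with $0<y'<y$ lie in $I'$. As $\Phi$ is decreasing, $\Phi_{y-1}\le C\ee^{-cR}\Im\psi_0$. We apply this to the smallest such $y$, do the same for $y<0$, and integrate over $\epsilon$ and $E$. The result is
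\[
\iint\hat\cc\;\mathbf 1\{|\hat\nabla\zeta|>R\}\le C\ee^{-cR}\iint\hat\cc\le C\ee^{-cR}.
\]
So the region $|\hat\nabla\zeta|>R$ contributes at most $C\ee^{-cR/2}$ to $\cD(\zeta,\zeta)$. For the gradient truncated at height $R$, convergence in $L^2$ follows from $\hat\cc^{1/2}\to\hat\cc_0^{1/2}$ in $L^2$ and $\hat\nabla\zeta\to\xi\zeta'$ pointwise. Letting $R\to\infty$ completes the proof. \qed

\section{The two-resolvent law: Proof of Proposition \ref{prop:law}}\label{sec:law}

Throughout, $z=E+\ii\eta$ and all estimates are uniform in $E\in\R$. Note that $\eta^{-1}\preceq\lambda^{-2}$. We let $\phi$ be a deterministic real diagonal operator with $\|\phi\|\le1$ and put $S:=G\phi G^*$.

\subsection{A priori bounds}\label{sec:apriori}

\begin{lemma}\label{lem:apriori}
For each $y\in\Z^d$, with very high probability,
\[
|G_{yy}|\preceq1,\qquad \|G\delta_y\|\preceq\lambda^{-1},\qquad \|G\delta_y\|_4\preceq\lambda^{-3/7},\qquad \|S\delta_y\|_4\preceq\lambda^{-17/7}.
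\]
\end{lemma}

\begin{proof}
Let $V^\circ$ be the restriction of $V$ to $|x-y|\le\lambda^{-4}$, and let $G^\circ$ be the corresponding resolvent. By \eqref{eq:CT} and the resolvent identity, $G-G^\circ$ is negligible on the vectors $\delta_y$ and $\phi G^*\delta_y$.

Let $\eta_0:=\lambda^{2-\kappa}$, $z_0:=E+\ii\eta_0$ and $B:=|H_0-FX-z_0|^{-1/2}$. By Lemma \ref{lem:free},
\begin{equation}\label{eq:B}
\|B\|^2\le\eta_0^{-1},\qquad \|B\|_{1\to2}\lesssim|\log\lambda|,\qquad \|B\|_{2\to4}\lesssim\lambda^{-3/7}.
\end{equation}
We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp}. If $Y_x$ are independent centered Hermitian $n\times n$ matrices with $Y_x^2\le A_x^2$ for deterministic $A_x$, then
\[
\mathbf P\Big(\Big\|\sum_xY_x\Big\|\ge s\Big)\le2n\exp\Big(-\frac{s^2}{8\|\sum_xA_x^2\|}\Big).
\]
Take $Y_x=\lambda V_x^\circ|B\delta_x\rangle\langle B\delta_x|$. These act on a space of dimension $n\lesssim\lambda^{-4d}$, and
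\[
\Big\|\sum_xA_x^2\Big\|\lesssim\lambda^2\|B\|_{1\to2}^2\|B\|^2\lesssim\lambda^\kappa|\log\lambda|^2 .
\]
Hence $\|\lambda BV^\circ B\|\le\frac12$ with very high probability. On this event,
\[
G^\circ(z_0)=B(O+\lambda BV^\circ B)^{-1}B,
\]
where $O$ is the unitary phase of $H_0-FX-z_0$, and the middle factor has norm at most two. We insert this into
\[
G^\circ(z)=G^\circ(z_0)+(z-z_0)G^\circ(z_0)^2+(z-z_0)^2G^\circ(z_0)G^\circ(z)G^\circ(z_0).
\]
This gives $G^\circ(z)=BQB$ with $\|Q\|\le10\eta_0/\eta\preceq1$. The first three bounds follow from \eqref{eq:B}. For the last one, use $\|G^\circ\|_{2\to4}\preceq\lambda^{-10/7}$ and $\|G^*\delta_y\|=\|G\delta_y\|$.
\end{proof}

Since $\|G\|\le1/\eta$ always, these bounds also hold for all moments. In particular, $|m|\preceq1$.

\begin{proof}[Proof of Proposition \ref{prop:law}(b)]
Write $R=(H_0+D)^{-1}$ for $R\in\{G,M\}$, and put $n_x:=\|R\delta_x\|$. Then $|D_x|n_x\le1+\sum_{|y-x|=1}n_y$. For $|x|\le\lambda^{-1}$ we have $|D_x|\ge|E|-o(1)\ge2d+\delta/2$. Iterate $\lfloor\lambda^{-1}\rfloor$ times, starting from $x=0$ and ending with $n_x\le1/\eta$. Each step gains the factor $2d/(|E|-o(1))<1$, and summing the geometric series gives the claim.
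\end{proof}

\subsection{Concentration and expansion}\label{sec:expansion}

If $V_x$ is changed by $\Delta$ with $|\Delta|\le2C_V$, then $G$ changes to
\begin{equation}\label{eq:rankone}
G'=G-a\,G\delta_x\delta_x^TG,\qquad a=\frac{\lambda\Delta}{1+\lambda\Delta G_{xx}} .
\end{equation}
On the event of Lemma \ref{lem:apriori} at $x$, we have $|a|\lesssim\lambda$ and $|aG_{xx}|\le\frac12$. In each sum over sites below, we may assume that this event holds at all sites. Indeed, sites farther than $\lambda^{-4}$ from the base point contribute negligibly by \eqref{eq:CT}. For the remaining sites we take a union bound, and on the exceptional event the sums are bounded by a power of $1/\eta$. We do not display these negligible errors.

By \eqref{eq:rankone},
\[
|G'_{yy}-G_{yy}|\lesssim\lambda|G_{yx}|^2,\qquad |S'_{yy}-S_{yy}|\lesssim\lambda|G_{yx}||S_{xy}|+\lambda^2|G_{yx}|^2|S_{xx}|,
\]
and $|S_{xx}|\le\|G\delta_x\|^2\preceq\lambda^{-2}$. The Efron--Stein inequality and Lemma \ref{lem:apriori} give
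\begin{equation}\label{eq:var}
\begin{split}
\mathrm{Var}\,G_{yy}&\lesssim\lambda^2\,\E\|G\delta_y\|_4^4\preceq\lambda^{2/7},\\
\mathrm{Var}\,S_{yy}&\preceq\E\big[\lambda^2\|G\delta_y\|_4^2\|S\delta_y\|_4^2+\|G\delta_y\|_4^4\big]\preceq\lambda^{-26/7}.
\end{split}
\end{equation}

Let $\partial_y:=\partial/\partial V_y$. Taylor expansion at $V_y=0$ shows that, for smooth $\Psi$,
\begin{equation}\label{eq:stein}
|\E V_y\Psi-\E\partial_y\Psi|\lesssim\E\sup_{|V_y|\le C_V}|\partial_y^2\Psi| .
\end{equation}
We apply this in the identity $G=M-M(\lambda V+\lambda^2m(z+FX))G$. Put $\mathring G_y:=G_{yy}-\E G_{yy}$.

\smallskip
\noindent\underline{One resolvent.} For deterministic $\psi\in\ell^2$, we have $\partial_y(G\psi)_y=-\lambda G_{yy}(G\psi)_y$. By \eqref{eq:rankone}, the supremum of the second derivative is $\cO_\preceq(\lambda^2|(G\psi)_y|)$. Hence
\[
\E(G\psi)_0-(M\psi)_0=\lambda^2\sum_yM_{0y}\E\big[\mathring G_y(G\psi)_y\big]+\cO_\preceq\Big(\lambda^3\sum_y|M_{0y}|\,\E|(G\psi)_y|\Big).
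\]
By \eqref{eq:var} and Cauchy--Schwarz, this is $\cO_\preceq\big(\lambda^{15/7}\|M\delta_0\|(\E\|G\psi\|^2)^{1/2}\big)$. The supremum over unit vectors $\psi$ gives $\|(\E G-M)\delta_0\|\preceq\lambda^{1/7}\|M\delta_0\|$. For small $\kappa$, it follows that $\|M\delta_0\|\lesssim\E\|G\delta_0\|$. Taking also $\psi=\delta_0$, we conclude that
\begin{equation}\label{eq:single}
\|M\delta_0\|\preceq\lambda^{-1},\qquad \|(\E G-M)\delta_0\|\preceq\lambda^{-6/7},\qquad |m-M_{00}|\preceq\lambda^{1/7}.
\end{equation}
For small $\kappa$, the last bound is at most $\lambda^\kappa\le\te$. This is the first claim in (a).

\smallskip
\noindent\underline{Two resolvents.} We have $\partial_yS_{y0}=-\lambda(G_{yy}S_{y0}+S_{yy}\bar G_{0y})$ and
\[
\partial_y^2S_{y0}=2\lambda^2\big(G_{yy}^2S_{y0}+2\Re G_{yy}\,S_{yy}\bar G_{0y}\big).
\]
By \eqref{eq:rankone}, the supremum of the latter over $V_y$ is $\cO_\preceq(\lambda^2|S_{y0}|+|G_{0y}|)$. Since $\|S\delta_0\|\le\|G\delta_0\|/\eta\preceq\lambda^{-3}$, the expansion \eqref{eq:stein} gives
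\[
\E S_{00}=\E(M\phi G^*)_{00}+\lambda^2\sum_yM_{0y}\E\big[\mathring G_yS_{y0}\big]+\lambda^2\sum_yM_{0y}\E\big[S_{yy}\bar G_{0y}\big]+\cO_\preceq(\lambda^{-1}).
\]
We make four replacements, and bound each error by Cauchy--Schwarz, \eqref{eq:var} and \eqref{eq:single}.
\begin{itemize}
\item Replacing $\E G^*$ by $M^*$ in the first term costs $\lambda^{-1}\lambda^{-6/7}$.
\item Dropping the second term costs $\lambda^2\lambda^{-1}\lambda^{1/7}\lambda^{-3}$.
\item Replacing $S_{yy}$ by $\E S_{yy}$ in the third term costs $\lambda^2\lambda^{-1}\lambda^{-13/7}\lambda^{-1}$.
\item Then replacing $\E\bar G_{0y}$ by $\bar M_{0y}$ costs $\lambda^2\lambda^{-1}\lambda^{-2}\lambda^{-6/7}$.
\end{itemize}
Each product equals $\lambda^{-13/7}$. Thus
\[
\lambda^2\E S_{00}=\lambda^2\sum_y|M_{0y}|^2\big(\phi_y+\lambda^2\E S_{yy}\big)+\cO_\preceq(\lambda^{1/7}).
\]
If $\phi_x=\varphi(x_1)$, then $\phi_y+\lambda^2\E S_{yy}=\sum_n\varphi(n)\Theta_{n-y_1}(E+Fy_1)$. So the error term equals $\sum_n\varphi(n)r_n(E)$, and the choice $\varphi(n)=\mathrm{sgn}\,r_n(E)$ gives $\sum_n|r_n(E)|\preceq\lambda^{1/7}$.

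\begin{proof}[Proof of Proposition \ref{prop:law}(c)]
We use the last bound when $\mathrm{dist}(E,I)\le1$. For the other energies we estimate each term of \eqref{eq:ladder} separately. Part (b) and $\sum_n\Theta_n=\gamma/\te\preceq1$ give $\sum_n|r_n|\preceq\lambda^2/(1+E^2)$. The weight $(1+\lambda^2|n|)^2$ is $\cO_\preceq(1)$ for $|n|\le\lambda^{-2-2\kappa}$. For larger $|n|$, \eqref{eq:CT} gives $|r_n|\lesssim\lambda^{-C}\ee^{-c\eta|n|}/(1+E^2)$, which contributes negligibly.
\end{proof}

\subsection{Convergence of the self-energy}

It remains to prove that $M_{00}(z)-m_0(z)\to0$ uniformly in $E$. With \eqref{eq:single} and the uniform continuity of $m_0$, this completes (a).

The operator $A:=h-FX-\lambda^2m(z+FX)$ on $\ell^2(\Z)$ has $\Im A\le0$, so $\ee^{-\ii tA}$ is a contraction for $t\ge0$. Separating the first coordinate, we get
\[
M_{00}(z)-m_0(z)=\ii\int_0^\infty\ee^{\ii zt}\big(\mathfrak a(t)-J_0(2t)\big)J_0(2t)^{d-1}\dif t,\qquad \mathfrak a(t):=\langle\delta_0,\ee^{-\ii tA}\delta_0\rangle .
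\]
Here $|J_0(2t)|^{d-1}\lesssim(1+t)^{-1}$. Let $T_0:=\lambda^{-1}$. For $0\le t\le T_0$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
\big\|\ee^{-\ii tA}-\ee^{-\ii t(h-FX)}\big\|\preceq\lambda .
\end{equation}
By \eqref{eq:stark}, $\mathfrak a(t)=J_0(s(t))+\cO_\preceq(\lambda)=J_0(2t)+\cO_\preceq(\lambda)$, since $|s(t)-2t|\le F^2t^3\le\lambda$. These times therefore contribute $o(1)$.

For later times we use an averaged bound. The vectors $\ee^{\ii t(h-FX)}\delta_0$ have the Gram kernel $J_0(s(t-t'))$. By Schur's test, for $\|\psi\|\le1$,
\[
\int_0^{T_0}\big|\langle\delta_0,\ee^{-\ii t(h-FX)}\psi\rangle\big|^2\dif t\le\int_{-T_0}^{T_0}|J_0(s(t))|\dif t\lesssim T_0^{1/2}.
\]
Take $\psi=\ee^{-\ii t_0A}\delta_0$ and use \eqref{eq:duh}. It follows that the mean of $|\mathfrak a|$ over any interval $[t_0,t_0+T_0]$ with $t_0\ge0$ is $\cO(\lambda^{1/4})$. Hence the times $t\ge T_0$ contribute at most
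\[
C\int_{T_0}^\infty\ee^{-\eta t}\big(|\mathfrak a(t)|+t^{-1/2}\big)\frac{\mathrm dt}t\lesssim\lambda^{1/4}|\log\lambda|\to0 .
\]
This finishes the proof of Proposition \ref{prop:law}. \qed

\appendix

\section{The free dynamics in a field}\label{app}

The operators $\ee^{-\ii t'FX}h\,\ee^{\ii t'FX}$ are commuting Fourier multipliers with symbols $2\cos(k+Ft')$. Integrating over $t'\in[0,t]$, we obtain
\begin{equation}\label{eq:stark}
\big|\ee^{-\ii t(h-FX)}(a,b)\big|=|J_{a-b}(s(t))|,\qquad \ee^{-\ii t(h-FX)}(0,0)=J_0(s(t)),
\end{equation}
where $s(t):=\frac4F\sin\frac{Ft}2$. For $|t|\le1/F$ we have $|t|\le|s(t)|\le2|t|$.

We use two bounds that are uniform in $n\in\Z$:
\begin{equation}\label{eq:bessel}
|J_n(s)|\le|s|^{-1/3},\qquad \int_0^TJ_n(2t)^2\dif t\lesssim\log T\quad(T\ge2).
\end{equation}
The first is due to Landau \cite{Landau}. For the second, use $|(h-z)^{-1}_{n0}|^2\le|z^2-4|^{-1}$ and Plancherel's theorem:
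\[
\int_0^\infty\ee^{-2t/T}J_n(2t)^2\dif t\le\frac1{2\pi}\int_\R\frac{\mathrm dE}{|(E+\ii/T)^2-4|}\lesssim\log T .
\]

\begin{lemma}\label{lem:free}
Let $d\ge3$, $0<F\le\lambda^2$ and $\eta_0=\lambda^{2-\kappa}$. Then $B=|H_0-FX-E-\ii\eta_0|^{-1/2}$ satisfies \eqref{eq:B}, uniformly in $E\in\R$.
\end{lemma}

\begin{proof}
The first bound is the spectral theorem. With the modified Bessel function $K_0$, which satisfies $0\le K_0(s)\lesssim(1+|\log s|)\ee^{-s}$, we have
\[
B^2=\frac1\pi\int_\R K_0(\eta_0|t|)\,\ee^{-\ii t(H_0-FX-E)}\dif t .
\]
For $1\le R\le\lambda^{-2}$, split $B^2=B_<+B_>$ according to whether $|t|\le R$ or $|t|>R$. Then $\|B_<\|\lesssim R|\log\lambda|$ and $\|B_>\|\le1/\eta_0$.

The times $|t|>\lambda^{-2}$ are negligible in $B_>$. For the other times, the kernel of the propagator is a product of $d$ Bessel functions, up to a phase. We bound the first factor by $R^{-1/3}$, using \eqref{eq:stark} and \eqref{eq:bessel}. The next two are integrated by Cauchy--Schwarz and \eqref{eq:bessel}, and the others are at most one. This gives $\|B_>\|_{1\to\infty}\lesssim R^{-1/3}|\log\lambda|^2$.

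With $R=1$ we get $\|B\|_{1\to2}^2=\|B^2\|_{1\to\infty}\lesssim|\log\lambda|^2$. With $R=\eta_0^{-3/7}$, Riesz--Thorin interpolation yields
\[
\|B\|_{2\to4}^2=\|B^2\|_{4/3\to4}\le\|B_<\|+\big(\|B_>\|\,\|B_>\|_{1\to\infty}\big)^{1/2}\lesssim\eta_0^{-3/7}|\log\lambda|\lesssim\lambda^{-6/7}.\qedhere
\]
\end{proof}

\end{document}
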